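\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\bo}{\mathbf o}
\newcommand{\ba}{\mathbf a}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Triangulated balls and spanning spheres in random complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
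We find when the Linial--Meshulam complex $Y_d(n,p)$ contains a triangulated $d$-ball whose boundary is that of a given simplex, and when it contains a triangulated $d$-sphere through all $n$ vertices. For every $d\ge14$ the two properties have sharp thresholds, at $(\alpha n)^{-1/d}$ and $(\alpha n/e)^{-1/d}$ respectively, where $\alpha=(d+1)^{d+1}/d^d$. The results are unconditional: we do not assume that the number of triangulated spheres is exponential in the number of facets. They follow from a bound on the number of spheres that exceed the Lower Bound Theorem by a given number of facets. We also show that for every $d\ge3$ there are at most $C^m m^{3m/(d+1)}$ triangulated $d$-manifolds with $m$ facets.
\end{abstract}

\maketitle

\section{Introduction}
How dense must a random $d$-dimensional simplicial complex be before it contains a triangulated ball with a prescribed boundary, or a triangulated sphere that passes through all of its vertices? For $d=1$ these are the questions of when two given vertices of a random graph are connected and when the graph is Hamiltonian. For $d=2$ the sharp thresholds were found by Luria and Peled~\cite{LuP22} and by Luria and Tessler~\cite{LT19}, using Tutte's enumeration of planar triangulations. No such enumeration is available for $d\ge3$, where it is a well-known open problem whether the number of spheres is even exponential in the number of facets. This blocks the first moment argument, and with it the lower bounds on both thresholds; see~\S\ref{subsec:related}.

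We determine both sharp thresholds in every dimension $d\ge14$. The plan is taken from the work of Benjamini, Lubetzky and Peled~\cite{BLP} on minimum weight fillings of a triangle. There, the fillings of positive genus are superexponentially many, but each handle costs the filling two vertices, and hence two powers of $n$. A count that is sharp for the sphere and crude for each handle is therefore enough. We carry this out in high dimension, where stacked spheres play the part of planar triangulations and the number of surplus facets plays the part of the genus. Most of the work goes into proving the required count.

\subsection{Setup and main results}\label{subsec:main}
The Linial--Meshulam complex $Y_d(n,p)$ \cite{LM06,MW09} has vertex set $[n]$ and a complete $(d-1)$-skeleton, and contains each $d$-dimensional face independently with probability $p$. Throughout, $d\ge3$ is fixed and all constants may depend on it. Faces of dimension $d$ and $d-1$ are called \emph{facets} and \emph{ridges}. Let $\bo=\{1,\ldots,d+1\}$. A \emph{ball filling} of $\partial\bo$ is a subcomplex homeomorphic to the $d$-ball whose boundary is $\partial\bo$. A \emph{spanning sphere} is a subcomplex homeomorphic to the $d$-sphere that contains all $n$ vertices.

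To \emph{stack} a facet is to replace it by the cone from a new vertex over its boundary. The balls obtained from a simplex by repeated stacking are called \emph{stacked}, and so are the spheres obtained in this way from $\partial\Delta$, the boundary of a $(d+1)$-simplex. Stacked fillings of $\partial\bo$ with $k$ unlabeled inner vertices correspond to $(d+1)$-ary trees, so their number is
\begin{equation}\label{eq:fuss}
\mathsf F_k=\frac1{dk+1}\binom{(d+1)k}{k}=\alpha^{k-o(k)}\qquad\mbox{for}\qquad\alpha=\frac{(d+1)^{d+1}}{d^d}\,.
\end{equation}
Lubetzky and Peled~\cite{LP23} found the threshold for a stacked filling. Our first theorem says that no other ball appears earlier.

\begin{maintheorem}\label{thm:ball}
Fix $d\ge14$ and $0<\epsilon<1$. Then
\[
\P\big(Y_d(n,p)\mbox{ contains a ball filling of }\partial\bo\big)=
\begin{cases}
O(n^{-1/d})&\mbox{if }p\le(1-\epsilon)(\alpha n)^{-1/d}\,,\\
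1-o(1)&\mbox{if }p\ge(1+\epsilon)(\alpha n)^{-1/d}\,.
\end{cases}
\]
\end{maintheorem}

The situation is different for $d=2$, where $\alpha=27/4$ while the threshold is governed by Tutte's constant $256/27$. The second theorem concerns the high-dimensional form of Hamiltonicity.

\begin{maintheorem}\label{thm:spanning}
Fix $d\ge14$ and $0<\epsilon<1$. Then
\[
\P\big(Y_d(n,p)\mbox{ contains a spanning sphere}\big)=
\begin{cases}
o(1)&\mbox{if }p\le(1-\epsilon)(\alpha n/e)^{-1/d}\,,\\
1-o(1)&\mbox{if }p\ge(1+\epsilon)(\alpha n/e)^{-1/d}\,.
\end{cases}
\]
\end{maintheorem}

It also follows that, under independent $\mathrm U(0,1)$ weights on the facets, the lightest spanning sphere has weight of order $n^{1-1/d}$ (Corollary~\ref{cor:weight}).

Our enumeration holds for a class that is wider than spheres. A \emph{homology $d$-manifold} is a finite, connected, pure $d$-dimensional simplicial complex in which the link $\lk\tau$ of each nonempty face $\tau$ has the $\F_2$-homology of a sphere of dimension $d-|\tau|$. It is a \emph{homology sphere} if this also holds for $\tau=\emptyset$. Every triangulation of a closed connected manifold is a homology manifold, and every triangulation of a sphere is a homology sphere. If a homology sphere $M$ has $v$ vertices and $m$ facets, we define its \emph{excess} $g=g(M)$ by
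\begin{equation}\label{eq:excess}
m=d(v-d-1)+2+g\,.
\end{equation}
Stacked spheres have excess $0$, and $g\ge0$ by the Lower Bound Theorem~\cite{Bar73,Kal87}. Let $S_d(v,g)$ be the number of isomorphism types of homology $d$-spheres with $v$ vertices and excess $g$.

\begin{maintheorem}\label{thm:count}
The following holds with $\theta=0.999$.
\begin{enumerate}[(i)]
\item For every $d\ge3$ there is a constant $C$ such that the number of isomorphism types of homology $d$-manifolds with $m$ facets is at most $C^m m^{3m/(d+1)}$.
\item For every $d\ge14$ and $\epsilon>0$ there is a constant $C$ such that, for all $v$ and $g$,
\[
S_d(v,g)\le C^{g+1}(\alpha+\epsilon)^v\,v^{\theta g/d}\,.
\]
\end{enumerate}
\end{maintheorem}

What matters in Part~(ii) is that $\theta<1$. When $p$ is of order $n^{-1/d}$, a unit of excess multiplies the probability of a sphere by $p$, and multiplies the bound on the number of spheres by only $Cn^{\theta/d}$.

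We do not prove Theorems~\ref{thm:ball} and~\ref{thm:spanning} for $3\le d\le13$. Their existence statements hold for every $d\ge3$, but the nonexistence statements use a numerical inequality (Claim~\ref{clm:numbers}) that requires $d\ge14$.

\subsection{Related work}\label{subsec:related}
The results touch on three lines of research.

\subsubsection*{Fillings and spheres in random complexes}
For $d=2$, the thresholds of~\cite{LuP22} and~\cite{LT19} are those of Theorems~\ref{thm:ball} and~\ref{thm:spanning} with $256/27$ in place of $\alpha$. The weighted filling problem was solved in~\cite{BLP}, whose treatment of high genus was inspired by Dotterrer, Guth and Kahle~\cite{DGK18}. In higher dimension, the closest result is the theorem of Lubetzky and Peled~\cite{LP23}: for every $d\ge2$, the sharp threshold for a \emph{stacked} filling of $\partial\bo$ is $(\alpha n)^{-1/d}$. The existence statement of Theorem~\ref{thm:ball} is theirs. Georgakopoulos, Haslegrave and Larsson Danielsson~\cite{GHL} found the order of the minimum weight of a spanning $2$-sphere, and for $d\ge3$ they were limited by the lack of a bound on the number of spheres. The lower bound of Newman and Pavelka~\cite{NP} on the Tur\'an number of spheres is conditional for the same reason.

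\subsubsection*{Counting triangulations}
The question of whether there are at most $C^m$ triangulated $d$-spheres with $m$ facets comes from discrete quantum gravity, and was also raised by Gromov~\cite{Gro00}. Exponential bounds hold for locally constructible spheres, by Durhuus and J\'onsson~\cite{DJ95} and Benedetti and Ziegler~\cite{BZ11}. For colored triangulations of manifolds, which need not be simplicial complexes, Chapuy and Perarnau~\cite{CP21} proved superexponential upper and lower bounds that match in dimension $3$. As in their upper bound, the topological input to Theorem~\ref{thm:count}(i) is the planarity of $2$-dimensional links. To our knowledge, no bound of the form $m^{c_dm}$ with $c_d\to0$ was available, even for spheres. Theorem~\ref{thm:count} leaves the question of exponential growth open.

\subsubsection*{Random orders and short encodings}
We describe a manifold by revealing its facets in a random order, so that most of them are determined by two earlier neighbors. Random orders are used in this way to find small contagious sets in bootstrap percolation~\cite{ABW10}, and Morse counts averaged over vertex orders appear in the work of Bagchi and Datta~\cite{BD14}. The folds of~\S\ref{subsec:folds} are the local moves of~\cite{DJ95,BZ11}. The idea of recording local moves without recording their order is due to Sleator, Tarjan and Thurston~\cite{STT92}. As in~\cite{LuP22,BLP}, our second moment is computed on a subfamily chosen to control overlaps.

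\subsection*{Organization}
Section~\ref{sec:manifolds} gives the encoding of manifolds and proves Theorem~\ref{thm:count}(i). Section~\ref{sec:spheres} decomposes a sphere into pieces on which that encoding is efficient, and proves Theorem~\ref{thm:count}(ii). Theorems~\ref{thm:ball} and~\ref{thm:spanning} are proved in Section~\ref{sec:random}.

\section{Manifolds with a given number of facets}\label{sec:manifolds}

We will use the following standard properties of a homology $d$-manifold $M$. Each ridge lies in exactly two facets, which are then called \emph{adjacent}, and the resulting \emph{dual graph} is connected. Links are homology spheres. In particular, the link of a face with $d-1$ vertices is a cycle, and the link of a face with $d-2$ vertices is a triangulated $2$-sphere.

For a vertex $x$ of a facet $\sigma$, the second facet through $\sigma\setminus\{x\}$ has one vertex outside $\sigma$, which we call the \emph{opposite} of $x$ with respect to $\sigma$. Fix integers $L\ge3$ and $R$. A pair $\{x,x'\}\subset\sigma$ is \emph{short} if the cycle $\lk(\sigma\setminus\{x,x'\})$ has length at most $L$, and \emph{long} otherwise.

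A \emph{leveling} of $M$ assigns a level in $[R]$ to each facet, so that adjacent facets have different levels. A vertex $x\in\sigma$ is a \emph{descent} of $\sigma$ if the second facet through $\sigma\setminus\{x\}$ has a lower level than $\sigma$. Set
\[
\cost(\sigma)=\begin{cases}
2&\mbox{if $\sigma$ has no descents,}\\
0&\mbox{if some two descents of $\sigma$ form a short pair,}\\
1&\mbox{otherwise.}
\end{cases}
\]
The cost of the leveling is $\sum_\sigma\cost(\sigma)$.

\subsection{Encoding a manifold level by level}

\begin{lemma}\label{lem:encode}
There is a constant $C=C(d,L,R)$ with the following property. The number of isomorphism types of homology $d$-manifolds with $m$ facets and $v$ vertices that have a leveling of cost at most $W$ is at most
\[
C^m\,v^{W+d-1-v}\,,
\]
and there are no such manifolds if $W+d-1-v<0$.
\end{lemma}

\begin{proof}
Fix $v$. Given a leveled manifold $M$ with $v$ vertices, a \emph{$t$-cluster} is the subcomplex generated by a connected component of the dual graph restricted to the facets of level at most $t$. For a cluster $K$ with $|K|$ facets and $v(K)$ vertices, let
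\[
\xi(K)=\sum_{\sigma\in K}\cost(\sigma)+d-1-v(K)\,.
\]
Consider the set of all pairs $(\mbox{isomorphism type of }K,\ \xi(K))$ that arise from $t$-clusters with $m$ facets, in any leveled manifold with $v$ vertices. Let $A_t(m)$ be the sum of $v^{-\xi}$ over this set. We show by induction on $t$ that $\xi\ge0$ for all $t$-clusters and that $A_t(m)\le C_t^m$, where $C_t\ge1$ depends only on $d,L,t$. The lemma follows since $M$ is an $R$-cluster. There are no $0$-clusters, so we start with $C_0=1$.

Let $K$ be a $t$-cluster with $m$ facets. If $K$ is a single facet of level $t$, then this facet has no descents and $\xi(K)=0$. Otherwise, since facets of level $t$ are pairwise nonadjacent, each such facet of $K$ has a descent. Deleting them leaves $(t-1)$-clusters $K_1,\ldots,K_r$ with $r\ge1$. Join $K_i$ and $K_j$ if some facet of level $t$ is adjacent to both. This graph is connected, and we fix a spanning tree of it. Two joined clusters contain distinct ridges of one facet, so they share a face with $d-1$ vertices. We fix one such face for each tree edge, and rebuild $K$ in four steps.
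\begin{enumerate}[(a)]
\item Take disjoint copies of $K_1,\ldots,K_r$, and glue them along the faces chosen for the tree edges.
\item For each facet of level $t$ and cost $1$ in $K$, choose a ridge that it shares with a lower facet, and attach a simplex to this ridge using a new vertex. Let $m'$ be the number of these facets.
\item Identify the vertices that represent the same vertex of $K$. Let $I\ge0$ be the resulting decrease in the number of vertices.
\item Add the facets of level $t$ and cost $0$.
\end{enumerate}
A facet added in Step~(d) is the union of two ridges that are already present, so that step creates no vertices. Hence
\[
v(K)=\sum_{i=1}^r v(K_i)-(r-1)(d-1)+m'-I\,,
\]
which is equivalent to
\begin{equation}\label{eq:xi}
\xi(K)=\sum_{i=1}^r\xi(K_i)+I\,.
\end{equation}
In particular, $\xi(K)\ge0$.

We now count the choices in these steps. Fix, for each isomorphism type, a representative with ordered lists of its vertices and faces, and identify each $K_i$ with its representative. Root the spanning tree. Order the children of each node according to the position of the shared face in the list of the parent, and index the clusters in depth-first order. Suppose that the sequence of types $K_1,\ldots,K_r$ and the number $I$ are given.

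For Step~(a) we specify a plane tree, in at most $4^m$ ways. Suppose that $K_i$ has $f_i\le(d+1)^2|K_i|$ faces with $d-1$ vertices, and $k_i$ children. The faces that it shares with its children form a nondecreasing sequence, for which there are at most $2^{f_i+k_i}$ choices. The face that it shares with its parent, together with the gluing map, has at most $(d-1)!\,f_i$ choices. Since $r\le m$, the product of all these numbers is at most exponential in $m$.

Step~(b) is specified by a set of ridges, in at most $2^{(d+1)m}$ ways. In Step~(c) we partition at most $(d+1)m$ vertices into at most $v$ classes. We choose the set of first elements of the classes, and then the class of each of the $I$ other vertices, in at most $2^{(d+1)m}v^I$ ways.

After Step~(c) we have a subcomplex of $M$. A facet of cost $0$ is the union of two of its ridges $\rho,\rho'$, where $\rho\cap\rho'$ lies in at most $L$ ridges. Given $\rho$, there are at most $dL$ choices for $\rho'$. Each ridge serves at most one new facet, so Step~(d) has at most $(1+dL)^{(d+1)m}$ outcomes.

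In total there are at most $B^mv^I$ outcomes, for some $B=B(d,L)$. There are at most $(d+1)m$ values of $I$, and at most $2^m$ sequences $(|K_1|,\ldots,|K_r|)$. By~\eqref{eq:xi} and the induction hypothesis,
\[
A_t(m)\le1+(d+1)m\,(2BC_{t-1})^m\le C_t^m
\]
for a suitable $C_t$.
\end{proof}

\subsection{Random levelings}
Call a facet \emph{crowded} if two of its long pairs share a vertex. Thus the long pairs of an uncrowded facet form a matching.

\begin{claim}\label{clm:crowded}
A homology $d$-manifold with $m$ facets has at most $18\binom{d+1}3m/L$ crowded facets.
\end{claim}
\begin{proof}
Let $\{x,x'\}$ and $\{x,x''\}$ be long pairs of $\sigma$, and consider the $2$-sphere $\Sigma=\lk(\sigma\setminus\{x,x',x''\})$. In $\Sigma$, both ends of the edge $x'x''$ have degree greater than $L$. A $2$-sphere with $f$ triangles has at most $3f/L$ vertices of such degree. By planarity they span at most $9f/L$ edges, which lie in at most $18f/L$ triangles. The sum of $f$ over all $2$-dimensional links is $\binom{d+1}3m$.
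\end{proof}

Partition each facet $\sigma$ into \emph{classes} of vertices that have the same opposite. The \emph{type} of $\sigma$ is the nonincreasing list $\ba_\sigma=(a_1,\ldots,a_q)$ of class sizes, a partition of $d+1$. If $x$ and $x'$ have the same opposite $y$, then $\lk(\sigma\setminus\{x,x'\})$ is the triangle $xx'y$. A long pair therefore meets two different classes.

Write $a(x)$ for the size of the class of $x$. For a type $\ba$, let $\gamma(\ba)$ be the maximum of $\sum_{\{x,x'\}}1/(a(x)a(x'))$ over the matchings in which each pair meets two classes, and define
\begin{equation}\label{eq:w}
w(\ba)=\frac{2+q+\gamma(\ba)}{\prod_{i=1}^q(a_i+1)}\,.
\end{equation}

\begin{lemma}\label{lem:leveling}
For every $\delta>0$ there are $L$ and $R$ such that every homology $d$-manifold with $m$ facets has a leveling of cost at most $\sum_\sigma w(\ba_\sigma)+\delta m$.
\end{lemma}
\begin{proof}
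Give the vertices independent uniform heights $h(x)\in[L]$. The dual graph is $(d+1)$-regular, so it has a proper coloring $\chi$ with colors $0,\ldots,d+1$. Give $\sigma$ the level $(d+2)\sum_{x\in\sigma}h(x)+\chi(\sigma)$. This is a leveling with $R=(d+2)((d+1)L+1)$.

Fix an uncrowded facet $\sigma$ of type $(a_1,\ldots,a_q)$. With probability $1-O(1/L)$, the vertices of $\sigma$ and their $q$ opposites have distinct heights. Condition on this event. The relative order of these heights is then uniform, and $x$ is a descent exactly when it is higher than its opposite. The descents in different classes are independent, since they are decided by disjoint sets of vertices. A class of size $a$ contains no descent with probability $1/(a+1)$, and a given vertex is its only descent with probability $1/(a(a+1))$.

Let $P=\prod_i(a_i+1)^{-1}$. Then $\sigma$ has no descents with probability $P$, and exactly one with probability $qP$. Its set of descents is a given long pair $\{x,x'\}$ with probability $P/(a(x)a(x'))$. In all other cases its cost is $0$, because any three vertices of an uncrowded facet include a short pair. Thus $\E[\cost(\sigma)]\le w(\ba_\sigma)+O(1/L)$. By Claim~\ref{clm:crowded}, the crowded facets contribute $O(m/L)$ in total, and it remains to take $L$ large.
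\end{proof}

\begin{claim}\label{clm:numbers}
Every type satisfies $w(\ba)<3/(d+1)$. If $d\ge14$, $a_1\le d-2$ and $\ba\ne(d-2,3)$, then $w(\ba)\le0.995/d$.
\end{claim}
\begin{proof}
If $q=1$ then $w=3/(d+2)$, so let $q\ge2$. From $1/(aa')\le1/(2a^2)+1/(2a'^2)$ we get
\begin{equation}\label{eq:gamma}
\gamma(\ba)\le\sum_{i=1}^q\frac1{2a_i}\le\frac q2\,.
\end{equation}
The product in~\eqref{eq:w} decreases when a unit is moved from one part to a part that is at least as large. Hence
\[
w(\ba)\le f(q):=\frac{2+3q/2}{2^{q-1}(d+3-q)}\,.
\]
For $2\le q\le d$ we have $f(q+1)/f(q)\le\frac{13}{10}\cdot\frac34<1$. So $w(\ba)\le f(2)=5/(2d+2)$, which proves the first assertion.

For the second assertion, if $q\ge5$ then $dw(\ba)\le df(5)=19d/(32(d-2))<0.7$. The other types are covered by the following table.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lccc}
\toprule
type & $2+q+\gamma$ is at most & $\prod(a_i+1)$ is at least & $dw$ at $d=14$ is at most\\
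\midrule
$q=2$, $a_2\ge4$ & $17/4$ & $5(d-2)$ & $0.992$\\
$(d-2,2,1)$ & $\frac{11}2+\frac1{2(d-2)}$ & $6(d-1)$ & $0.995$\\
$q=3$, $a_1\le d-3$ & $13/2$ & $8(d-2)$ & $0.948$\\
$(d-2,1,1,1)$ & $7+\frac1{d-2}$ & $8(d-1)$ & $0.954$\\
$q=4$, $a_1\le d-3$ & $8$ & $12(d-2)$ & $0.778$\\
\bottomrule
\end{tabular}
\end{center}
Rows $1$, $3$ and $5$ use~\eqref{eq:gamma}. In rows $2$ and $4$ only three vertices lie outside the large class, and the best matching pairs two of them with each other and the third with a vertex of the large class. In every row the resulting bound on $dw$ decreases with $d$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:count}(i)}}]
There are finitely many types. By Lemma~\ref{lem:leveling} and Claim~\ref{clm:numbers}, we may thus choose $L,R$ so that every homology $d$-manifold has a leveling of cost at most $3m/(d+1)$. Each vertex lies in at least $d+1$ facets, so $d+1\le v\le m$. Apply Lemma~\ref{lem:encode} and sum over $v$.
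\end{proof}

\section{Spheres with a given excess}\label{sec:spheres}

In this section $d\ge14$, and \emph{sphere} means homology $d$-sphere. To prove Theorem~\ref{thm:count}(ii) we need a cost below $1/d$ per facet. We first simplify the sphere so as to remove the types that are excluded in Claim~\ref{clm:numbers}.

\subsection{Irreducible spheres}
The \emph{connected sum} $M_1\#M_2$ of two disjoint spheres is formed by identifying a facet of $M_1$ with a facet of $M_2$ and then deleting it. It is a sphere, and~\eqref{eq:excess} gives
\begin{equation}\label{eq:additive}
v(M_1\#M_2)=v(M_1)+v(M_2)-d-1\,,\qquad g(M_1\#M_2)=g(M_1)+g(M_2)\,.
\end{equation}
Stacking a facet is the same as taking a connected sum with $\partial\Delta$. A \emph{missing facet} of $M$ is a set $F\notin M$ of $d+1$ vertices with $\partial F\subset M$. The following fact is standard (cf.~\cite{Kal87,BD08}). It follows from Alexander duality, applied to the sphere $\partial(F\setminus\tau)$ in $\lk\tau$ for each $\tau\subsetneq F$.

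\begin{fact}\label{fact:sum}
A homology sphere with a missing facet is a connected sum of two homology spheres.
\end{fact}

Suppose that $\tau$ is a face of $M$ with $|\tau|\in\{2,3\}$, and that $\lk\tau=\partial B$ for a set $B\notin M$ of $d+2-|\tau|$ vertices. The (bistellar) \emph{flip} at $\tau$ replaces the facets $(\tau\cup B)\setminus\{z\}$ with $z\in B$ by those with $z\in\tau$. It preserves the vertex set and the homeomorphism type, and it lowers both the number of facets and the excess by $d+2-2|\tau|\ge1$. We call a sphere \emph{irreducible} if it is not $\partial\Delta$, has no missing facet, and admits no such flip.

\begin{claim}\label{clm:types}
Every facet of an irreducible sphere has a type with $a_1\le d-2$ and $\ba\ne(d-2,3)$.
\end{claim}
\begin{proof}
Let $A$ be a class of the facet $\sigma$ with $|A|\ge d-2$, and let $y$ be its opposite. Set $B=A\cup\{y\}$ and $\tau=\sigma\setminus A$. Then $\lk\tau$ contains $\partial B$, and so $\lk\tau=\partial B$ because the dual graph of $\lk\tau$ is connected.

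We first show that $|\tau|\le2$ implies $M\supseteq\partial(\tau\cup B)$, and hence $M=\partial\Delta$, a contradiction. This is immediate if $\tau=\emptyset$. If $|\tau|=1$, then $B$ is a facet since $M$ has no missing facet. If $\tau=\{a,b\}$, then $B\in M$ since there is no flip at $\tau$. The boundaries of $B\cup\{a\}$ and $B\cup\{b\}$ then lie in $M$, so both sets are facets.

Thus $|\tau|=3$, and again $B\in M$, so that $y$ is a vertex of $\lk A$. If $\tau$ were a single class, with opposite $z$, we would have $\lk A=\partial(\tau\cup\{z\})$. This is impossible, as $y\notin\sigma$ and $y\ne z$.
\end{proof}

\begin{corollary}\label{cor:irreducible}
An irreducible sphere has excess $g\ge1$ and at most $1002g$ facets. There is a constant $C$ such that the number of irreducible spheres with excess $g$ and at most $N$ vertices is at most $C^gN^{\theta g/d}$.
\end{corollary}
\begin{proof}
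By Claims~\ref{clm:numbers} and~\ref{clm:types}, and Lemma~\ref{lem:leveling} with $\delta=0.004/d$, an irreducible sphere has a leveling of cost at most $W=\theta m/d$. By~\eqref{eq:excess},
\[
W+d-1-v=\frac{\theta g}d-(1-\theta)(v-d-1)-\Big(2-\frac{2\theta}d\Big)\,.
\]
This is nonnegative by Lemma~\ref{lem:encode}. Hence $g\ge1$ and $d(v-d-1)\le999g$, which gives $m\le1002g$. The expression is also at most $\theta g/d$. Since $m$ and $g$ determine $v$, the bound follows by summing the estimate of Lemma~\ref{lem:encode} over $m\le1002g$.
\end{proof}

An \emph{$N$-sum} is an iterated connected sum of copies of $\partial\Delta$ and of irreducible spheres with at most $N$ vertices each. Its summands are arranged in a tree.

\begin{lemma}\label{lem:sums}
For every $0<s<1/\alpha$ there is $0<\delta<1$ such that, for all $N\ge1$, the number of $N$-sums with $v$ vertices and excess $g$ is at most $2s^{-v}\delta^{-g}N^{\theta g/d}$.
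\end{lemma}
\begin{proof}
Let $u=\delta N^{-\theta/d}$, and give each sphere the weight $s^{v-d-1}u^g$. By~\eqref{eq:additive}, weights multiply under connected sums. Root an $N$-sum at a facet with ordered vertices. It is then described by the rooted summand containing that facet and, for each other facet of this summand, either nothing or a rooted $N$-sum attached to it. Let $T_j$ be $1$ plus the total weight of the descriptions with at most $j$ generations of summands. Then $T_0=1$ and
\[
T_{j+1}\le1+sT_j^{d+1}+\sum_{M}(d+1)!\,|M|\,u^{g(M)}\,T_j^{|M|-1}\,,
\]
where $M$ runs over the irreducible spheres with at most $N$ vertices and $|M|$ is the number of facets. Suppose that $T_j\le1+1/d$. The second term is then at most $s\alpha/d$. By Corollary~\ref{cor:irreducible}, the sum is at most $\sum_{g\ge1}(C'\delta)^g$ for a constant $C'$, and we choose $\delta$ to make this at most $(1-s\alpha)/d$. Then $T_{j+1}\le1+1/d$. The total weight of all $N$-sums is therefore less than $2$, which implies the lemma.
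\end{proof}

\subsection{Folding connected sums}\label{subsec:folds}
It remains to account for the flips. We cannot afford to record their locations one after the other, so we describe them in a way that does not involve their order.

A \emph{side} of a $d$-simplex is the simplex together with one of its ridges. A \emph{gluing} is a finite family of disjoint $d$-simplices, a perfect matching of their sides, and a bijection between the two ridges in each matched pair. A sphere gives rise to a gluing. It is determined by this gluing, because the facets at any vertex are connected through ridges containing that vertex.

Let $G$ be a gluing, and let $\cP$ be a set of disjoint pairs of its simplices, each pair equipped with a bijection between the two vertex sets. Call the simplices in these pairs \emph{covered}. The \emph{$\cP$-walk} from a side of an uncovered simplex is defined as follows. Move to the matched side. If it belongs to an uncovered simplex, stop. Otherwise jump to the corresponding side of the partner simplex, and repeat.

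The walk alternates between two matchings on the sides, so it stops at a side other than the initial one. Matching the two ends of each walk, with the composed bijection, defines a gluing $G/\cP$ of the uncovered simplices. Concatenating walks shows that
\begin{equation}\label{eq:assoc}
(G/\cP)/\cP'=G/(\cP\cup\cP')\,.
\end{equation}
A connected sum is the special case in which $G=M_1\sqcup M_2$ and $\cP$ is a single pair.

We call $\cP$ a \emph{folding} if its pairs can be ordered as $P_1,P_2,\ldots$ so that, for each $i$, the two simplices of $P_i$ have sides that are matched in $G/\{P_1,\ldots,P_{i-1}\}$, and the bijection of $P_i$ extends the bijection between these sides. We \emph{mark} two such sides for each $i$.

\begin{claim}\label{clm:marks}
A folding of a given gluing is determined by its set of marked sides.
\end{claim}
\begin{proof}
Suppose that we have recovered a proper subset $\cJ$ of the folding $\cP$. If $i$ is the least index with $P_i\notin\cJ$, then the marked sides of $P_i$ are matched in $G/\cJ$. It therefore suffices to show that any two marked sides that are matched in $G/\cJ$ belong to one pair of $\cP$, with the correct bijection.

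Let two such sides belong to the simplices $F\in P_i$ and $F'\in P_j$, where $i\le j$, and let $F''$ be the partner of $F$. From the marked side of $F$, the $\cJ$-walk stops at $F'$ and the $\{P_1,\ldots,P_{i-1}\}$-walk stops at $F''$. The two walks agree until one of them stops. Neither $F'$ nor $F''$ is covered by $\cJ\cup\{P_1,\ldots,P_{i-1}\}$, so they stop together. Thus $F'=F''$ and the bijections agree.
\end{proof}

\begin{lemma}\label{lem:decompose}
Let $M$ be a sphere with at most $N$ vertices. Then $M=M^*/\cP$ for an $N$-sum $M^*$ and a folding $\cP$ such that, for some integer $\phi\ge0$,
\[
|\cP|\le2\phi\,,\qquad v(M^*)=v(M)+\phi\,,\qquad g(M^*)+\phi\le g(M)\,.
\]
\end{lemma}
\begin{proof}
We use induction on the number of facets. If $M$ is irreducible or equal to $\partial\Delta$, take $M^*=M$ and $\phi=0$.

Suppose that $M$ has a missing facet. By Fact~\ref{fact:sum} we have $M=M_1\#M_2$, and both summands have fewer facets and fewer vertices than $M$. Write $M_i=M_i^*/\cP_i$. Let $M^*=M_1^*\#M_2^*$, formed along the corresponding uncovered facets, and let $\cP=\cP_1\cup\cP_2$. Then $M=M^*/\cP$ by~\eqref{eq:assoc}. The walks that certify that $\cP_i$ is a folding visit only facets covered by $\cP_i$, so they are unaffected by the sum, and $\cP$ is a folding. By~\eqref{eq:additive} we may take $\phi=\phi_1+\phi_2$.

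Finally, suppose that a flip at $\tau$, with $\lk\tau=\partial B$, turns $M$ into $M'$. Write $F_z=(\tau\cup B)\setminus\{z\}$ and fix $a\in\tau$. Let $M''$ be obtained from $M'$ by stacking $F_a$ with a new vertex $a'$. The new facets are the sets $F'_z$, for $z\in F_a$, where $F'_z$ is $F_z$ with $a'$ in place of $a$. For each $b\in\tau\setminus\{a\}$, the facets $F_b$ and $F'_b$ are adjacent in $M''$. These one or two pairs therefore form a folding $\cP''$.

We claim that $M''/\cP''=M$. Renaming $a'$ as $a$ maps the uncovered facets bijectively to the facets of $M$. Every step of a walk preserves the renamed ridge pointwise, and each ridge of $M$ lies in exactly two facets, so the sides are matched as in $M$.

Now apply the induction hypothesis to $M'$, stack the uncovered facet that corresponds to $F_a$, and append $\cP''$ to the folding. This adds one vertex and at most two pairs, and leaves the excess of the $N$-sum unchanged. Since $g(M)\ge g(M')+1$, we may increase $\phi$ by one.
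\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:count}(ii)}}]
Apply Lemma~\ref{lem:decompose} with $N=v$ to a sphere with $v$ vertices and excess $g$. Both $\phi$ and $g(M^*)$ lie between $0$ and $g$. By Lemma~\ref{lem:sums}, the number of choices for $M^*$ is at most
\[
2(g+1)^2\,s^{-v-g}\,\delta^{-g}\,v^{\theta g/d}\,.
\]
By~\eqref{eq:excess}, $M^*$ has at most $(d+1)^2(v+g)$ sides, and at most $4g$ of them are marked. By Claim~\ref{clm:marks}, for any $0<\lambda<1$ the number of choices for $\cP$ is at most
\[
\lambda^{-4g}(1+\lambda)^{(d+1)^2(v+g)}\,.
\]
Choose $s<1/\alpha$ and $\lambda$ so that $s^{-1}(1+\lambda)^{(d+1)^2}\le\alpha+\epsilon$, and multiply the two bounds.
\end{proof}

\section{Balls and spanning spheres in the random complex}\label{sec:random}

\subsection{First moment over all spheres}

\begin{lemma}\label{lem:first}
Fix $d\ge14$ and $0<\epsilon<1$.
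\begin{enumerate}[(i)]
\item If $p=(1-\epsilon)(\alpha n)^{-1/d}$, then the expected number of ball fillings of $\partial\bo$ in $Y_d(n,p)$ is $O(p)$.
\item If $p=(1-\epsilon)(\alpha n/e)^{-1/d}$, then the expected number of spanning spheres in $Y_d(n,p)$ is $o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\alpha'>\alpha$ with $\kappa:=(1-\epsilon)^d\alpha'/\alpha<1$, and apply Theorem~\ref{thm:count}(ii) with base $\alpha'$. In both parts, $\zeta:=Cpn^{\theta/d}$ tends to $0$.

The simplex $\bo$ is present with probability $p$. Any other ball filling becomes a sphere when $\bo$ is added to it. An isomorphism type with $v$ vertices and $m$ facets gives rise in this way to at most $(d+1)!\,m\,n^{v-d-1}$ fillings, each present with probability $p^{m-1}$. By~\eqref{eq:excess} we have $m\le dv+g$, and the expectation in~(i) is at most
\[
p+(d+1)!\,p\sum_{v\le n}\sum_{g\ge0}(dv+g)\,S_d(v,g)\,(np^d)^{v-d-1}p^g
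\le p+O(p)\sum_{v,g\ge0}(dv+g)\,\kappa^v\zeta^g=O(p)\,.
\]
Similarly, by Stirling's formula the expectation in~(ii) is at most
\[
n!\sum_{g\ge0}S_d(n,g)\,p^{d(n-d-1)+2+g}\le n^{O(1)}\kappa^n\sum_{g\ge0}\zeta^g=o(1)\,.\qedhere
\]
\end{proof}

\subsection{Second moment for stacked spheres}
This subsection applies to every $d\ge3$. Let $S$ be a nonempty set of facets of a sphere $T$, which we identify with the subcomplex that it generates. A vertex of $S$ is \emph{exposed} if it lies in a facet of $T$ outside $S$. We say that $S$ has \emph{parameters} $(v,c,b)$ if it has $v$ vertices, $c$ connected components and $b$ exposed vertices.

\begin{claim}\label{clm:deficit}
Let $T$ be a stacked sphere whose graph has maximum degree at most $\Lambda$, and let $S\subseteq T$ have parameters $(v,c,b)$. Then
\[
dv-|S|\ge\max\big\{(d^2-1)c\,,\ (d+1)^{-\Lambda}\,b\big\}\,.
\]
\end{claim}
\begin{proof}
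Build $T$ by stacking, and along the way give each facet an \emph{owner} among its vertices. The owners of the $d+2$ facets of the initial $\partial\Delta$ are distinct, and are chosen uniformly subject to this. When a facet owned by $x$ is stacked with a new vertex $y$, one of the $d$ new facets that contain $x$ is chosen uniformly and given to $x$, and the other $d$ new facets are given to $y$. In the end, each initial vertex owns one facet and every other vertex owns $d$.

Since $T$ is a tree-like connected sum of copies of $\partial\Delta$, we may start from any summand. Given a component of $S$ with $v'$ vertices, start from the summand containing one of its facets. Then $d+1$ of its vertices own one facet each, so it has at most $dv'-(d^2-1)$ facets. Summing over the components gives the first bound.

Next, let $x$ be a vertex of a facet $\sigma\in T$. When $x$ is created, it owns the current ancestor of $\sigma$ with probability at least $1/(d+1)$. Each later stacking of an ancestor passes this ownership to the next ancestor with probability $1/d$. It also adds a neighbor of $x$, so there are fewer than $\Lambda$ such stackings. Thus $x$ owns $\sigma$ with probability at least $(d+1)^{-\Lambda}$. The vertices of $S$ own at most $dv$ facets. These include all the facets of $S$ and, in expectation, at least $(d+1)^{-\Lambda}b$ others.
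\end{proof}

We use a family of stacked spheres that has bounded degrees and almost the full growth rate. Fix a large integer $k$, and let $r=\lfloor(n-d-1)/(k+1)\rfloor$ and $N=n-kr$. The \emph{backbone} is the boundary of the union of the $(d+1)$-simplices $\{z_i,\ldots,z_{i+d+1}\}$, $1\le i\le N-d-1$. It is a stacked sphere, and for $1\le i\le r$ the set $F_i=\{z_i,z_{i+2},z_{i+3},\ldots,z_{i+d+1}\}$ is one of its facets. Let $U$ be the random sphere obtained by replacing each $F_i$ by an independent uniform choice among the $\mathsf F_k$ stacked fillings of $\partial F_i$ with $k$ inner vertices. We call these fillings \emph{blocks}.

Name the inner vertices of the $i$-th block $(i,1),\ldots,(i,k)$, using a fixed order for each filling. All outcomes of $U$ then have the same $n$ vertices. Their graphs lie in one graph $G^*$, which consists of the backbone together with a clique on each block, and has maximum degree at most $\Lambda=(d+1)(k+2)$. In the rest of this subsection, $C$ denotes constants that may depend on $k$.

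\begin{lemma}\label{lem:embeddings}
There are numbers $\beta_k$, with $\beta_k\to1/\alpha$ as $k\to\infty$, such that the following holds. If $T$ is isomorphic to an outcome of $U$ and $S\subseteq T$ has parameters $(v,c,b)$, then the expected number of injective simplicial maps $f:S\to U$ is at most $(Cn)^cC^b\beta_k^v$.
\end{lemma}
\begin{proof}
Consider such a map $f$. If $x\in S$ is not exposed, then its link in $S$ is a $(d-1)$-sphere, which must be mapped onto the link of $f(x)$. So every facet of $U$ at $f(x)$ lies in the image. Call a block \emph{clean} if it contains a vertex of the image but does not contain the image of an exposed vertex. Since blocks are connected, a clean block lies entirely in the image.

Let $j$ be the number of clean blocks. At most $(d+1)b$ other blocks meet the image. All but at most $k+d+1$ vertices of $U$ are either an inner vertex of a block or one of $z_1,\ldots,z_r$. Hence
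\begin{equation}\label{eq:clean}
kj\le v\le(k+1)\big(j+(d+1)b\big)+k+d+1\,.
\end{equation}
Let $Q$ be the graph of $f(S)$ with the inner vertices of the clean blocks deleted. It still has $c$ components, because the boundary of a clean block is a clique in the image. By~\eqref{eq:clean}, it has $v-kj\le q_0:=v/k+C(b+1)$ vertices.

We first count the possibilities for the set of pairs $(x,f(x))$ with $f(x)\in Q$. Join $(x,z)$ to $(x',z')$ if $xx'$ is an edge of $T$ and $zz'$ is an edge of $G^*$. This graph has maximum degree at most $\Lambda^2$, so at most $(e\Lambda^2)^q$ connected sets of size $q$ contain a given vertex. Our set is a union of connected sets, one for each component of $S$. If these components have $v_1,\ldots,v_c$ vertices, then a pair in each can be chosen in at most $\prod_i nv_i\le(kn)^ce^{v/k}$ ways. There are at most $2^{q_0}$ choices for the sizes of the connected sets. There are also at most $2^{q_0}$ choices for the set of clean blocks, since $z_i\in Q$ whenever the $i$-th block is clean. Altogether this gives at most
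\[
(kn)^c\,e^{v/k}\,(4e\Lambda^2)^{q_0}
\]
possibilities.

Given these data, the preimage of a clean block is a set of facets of $T$ with a prescribed boundary over $\F_2$. There are at most two such sets, since the dual graph of $T$ is connected. Each of them is compatible with at most one filling of $\partial F_i$, and then determines $f$ on that block. The expected number of maps with the given data is therefore at most $(2/\mathsf F_k)^j$. By~\eqref{eq:clean}, $j\ge v/(k+1)-C(b+1)$. The lemma follows with
\[
\beta_k=(4e^2\Lambda^2)^{1/k}\,(2/\mathsf F_k)^{1/(k+1)}\,,
\]
which tends to $1/\alpha$ by~\eqref{eq:fuss}.
\end{proof}

\begin{lemma}\label{lem:second}
Fix $d\ge3$ and $\epsilon>0$. If $p=(1+\epsilon)(\alpha n/e)^{-1/d}$, then with high probability $Y_d(n,p)$ contains a stacked spanning sphere.
\end{lemma}
\begin{proof}
Choose $k$ so that $\kappa:=(1+1/k)\,\alpha\beta_k\,(1+\epsilon)^{-d}<1$. Let $X$ count the pairs that consist of an outcome of $U$ and a bijection from its vertices to $[n]$ that maps it into $Y_d(n,p)$. Let $T,T'$ be the spheres on $[n]$ given by two independent uniform choices of an outcome and a bijection. Then
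\begin{equation}\label{eq:second}
\frac{\E[X^2]}{(\E X)^2}=\E\big[p^{-|T\cap T'|}\big]\le1+\max_T\sum_{\emptyset\ne S\subseteq T}p^{-|S|}\,\P(S\subseteq T')\,.
\end{equation}
Fix $T$, and let $S$ have parameters $(v,c,b)$. Since $(n-v)!/n!\le(e/n)^v$, Lemma~\ref{lem:embeddings} gives
\[
\P(S\subseteq T')\le(Cn)^c\,C^b\,(e\beta_k/n)^v\,.
\]
To count the sets $S$, choose a vertex in each component and explore $S$ from these vertices in breadth-first order. It suffices to record which of the $v$ visited vertices are exposed, and which facets at each exposed vertex lie in $S$. Hence the number of sets with these parameters is at most
\[
n^c\binom vbC^b\le n^c\,(Ck)^b\,(1+1/k)^v\,.
\]
Finally, since $d^2-1\ge8d/3$, a convex combination of the bounds in Claim~\ref{clm:deficit} gives $dv-|S|\ge\frac73dc+\eta b$, where $\eta=\frac18(d+1)^{-\Lambda}$. As $np^d=(1+\epsilon)^de/\alpha$, the sum in~\eqref{eq:second} is at most
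\[
\sum_{v\ge1}\kappa^v\ \sum_{c\ge1}\big(Cn^2p^{7d/3}\big)^c\ \sum_{b\ge0}(Cp^\eta)^b=O(n^{-1/3})\,.
\]
Chebyshev's inequality shows that $X>0$ with high probability.
\end{proof}

\subsection{Proofs of the threshold theorems}

\begin{proof}[\textbf{\emph{Proofs of Theorems~\ref{thm:ball} and~\ref{thm:spanning}}}]
Both properties are increasing, so we may assume equality in the conditions on $p$. The nonexistence statements follow from Lemma~\ref{lem:first} and Markov's inequality. By~\cite{LP23}, if $p\ge(1+\epsilon)(\alpha n)^{-1/d}$ then with high probability $Y_d(n,p)$ contains a stacked filling of $\partial\bo$, which completes Theorem~\ref{thm:ball}. Lemma~\ref{lem:second} completes Theorem~\ref{thm:spanning}.
\end{proof}

\begin{corollary}\label{cor:weight}
Fix $d\ge14$, and give the $(d+1)$-subsets of $[n]$ independent $\mathrm U(0,1)$ weights. There are constants $c_1,c_2>0$ such that, with high probability, the minimum total weight of a spanning sphere lies between $c_1n^{1-1/d}$ and $c_2n^{1-1/d}$.
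\end{corollary}
\begin{proof}
Let $p_0=(\alpha n/e)^{-1/d}$. By Lemma~\ref{lem:second}, with high probability the facets of weight at most $2p_0$ contain a stacked spanning sphere. It has fewer than $dn$ facets, so its weight is at most $2dnp_0$.

Conversely, a spanning sphere has $m\ge n$ facets, and its weight is at most $\omega$ with probability at most $\omega^m/m!\le(e\omega/n)^m$. For $\omega=np_0/(2e)$ this is the probability that the sphere lies in $Y_d(n,p_0/2)$. By Lemma~\ref{lem:first}(ii), these probabilities sum to $o(1)$.
\end{proof}

\end{document}
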